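# The optimal error of private orthogonal range counting in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal error of differentially private orthogonal range counting on the grid $[n]^d$ for every fixed $d$. For large datasets under pure privacy, the optimal maximum error is $\Theta(\varepsilon^{-1}\log^{d+1}n)$ and the optimal mean error is $\Theta(\varepsilon^{-1}\log^{d+1/2}n)$. So the classical Laplace tree and wavelet mechanisms, recently proved optimal for $d=1$, are suboptimal for every $d\ge2$. We also obtain the optimal dependence on the dataset size under pure privacy, and tight bounds under approximate and local privacy. As a corollary, the $\log^{3/2}$ factor in the private measure of Boedihardjo, Strohmer and Vershynin is necessary.

## 1. Introduction

### 1.1 The problem

Fix $d\ge1$ and write $[n]=\{0,\dots,n-1\}$. A dataset $X=(X_1,\dots,X_m)$ consists of $m$ points of $[n]^d$. The goal is to release
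$$F_X(q)=\#\{i: X_i\le q\text{ coordinatewise}\},\qquad q\in[n]^d .$$
The count in any axis-parallel box is a signed sum of at most $2^d$ values of $F_X$. The optimal maximum error for $F_X$ and for all boxes therefore agree up to a factor $2^d$.

A mechanism $M$ is $(\varepsilon,\delta)$-differentially private (DP) if
$$\Pr(M(X)\in E)\le e^\varepsilon\Pr(M(X')\in E)+\delta$$
for all events $E$, whenever $X$ and $X'$ differ in one point. The case $\delta=0$ is *pure* DP.

In an *$\varepsilon$-local protocol*, user $i$ holds $X_i$ and the users send finitely many public messages. The law of each message depends only on its sender's point and the earlier messages. A user may speak many times. The whole transcript must be $(\varepsilon,0)$-DP, and the output is computed from the transcript.

For a function $w$ on a finite set, let $\|w\|_p=(\operatorname{avg}|w|^p)^{1/p}$ and $\|w\|_\infty=\max|w|$. Define
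$$\mathrm{Err}_p=\inf_M\max_X\ \mathbb E\|M(X)-F_X\|_p ,$$
with the infimum over $(\varepsilon,\delta)$-DP mechanisms. Define $\mathrm{Err}^{\rm loc}_p$ in the same way for $\varepsilon$-local protocols. Implied constants depend only on $d$ and on any parameters shown as subscripts.

### 1.2 Previous results

In this subsection $\varepsilon$ is constant and $m$ is a large polynomial in $n$.

**Dimension one.** This is offline continual counting [DNPR10, CSS11]. It was settled in 2026 by Bairaktari, Dahl and Larsen [BDL26] and by Harrison and Leeman [HL26]. Under pure DP the maximum error is $\Theta(\log^2n)$ and the root-mean-square error is $\Theta(\log^{3/2}n)$. The paper [HL26] also gives the optimal dependence on $\delta$.

**Upper bounds for $d\ge2$.** Under pure DP, the wavelet mechanism of Xiao, Wang and Gehrke [XWG11] and the tree mechanism of Chan, Shi and Song [CSS11] have root-mean-square error of order $\log^{3d/2}n$. By Bernstein's inequality their maximum error is $O(\log^{(3d+1)/2}n)$. General geometric mechanisms give root-mean-square error $\log^{d+O(1)}n$ [HT10, NTZ13]. Dwork, Naor, Reingold and Rothblum [DNRR15] reduce a very large grid to one of side about $m$, at additive cost $O(\log n)$. Under approximate DP, Gaussian noise gives maximum error $O(\log^{d+1/2}n\,\sqrt{\log(1/\delta)})$.

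**Lower bounds for $d\ge2$.** Discrepancy theory gives maximum error $\Omega(\log^{d-1}n)$ [MN12, MNT20]; see [PS26] for a recent overview. Factorization-norm bounds give root-mean-square error $\Omega(\log^dn)$ [ENU20, HUU23]. The one-dimensional bounds also apply.

**Local privacy.** Factorization norms characterize non-interactive protocols up to logarithmic factors [ENU20]. For $d=1$, Liu, Chang and Hu [LCH26] found the sharp integrated squared risk for estimating a distribution function, allowing interaction.

### 1.3 New results

**Theorem 1 (central model).** Let $0<\varepsilon\le1$ and $0\le\delta\le\varepsilon/16$. Assume that $\min(n,\varepsilon m)$ exceeds a constant depending on $d$. Put
$$\ell=\log\min(n,\varepsilon m),\qquad \lambda=\min\{\ell,\log(\varepsilon/\delta)\},$$
with $\lambda=\ell$ when $\delta=0$.

- **(a)** For every $1\le p<\infty$, $\ \mathrm{Err}_p\asymp_p \ell^{d}\sqrt\lambda/\varepsilon$.
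- **(b)** $\mathrm{Err}_\infty\gtrsim \ell^{d+1/2}\sqrt\lambda/\varepsilon$. If $n\le(\varepsilon m)^a$, then also $\mathrm{Err}_\infty\lesssim_a \ell^{d+1/2}\sqrt\lambda/\varepsilon$.
- **(c)** For $\delta=0$, with no relation assumed between $n$ and $m$,
$$\mathrm{Err}_\infty\asymp\frac{\ell^{d+1}}{\varepsilon}+\min\Big\{m,\frac{\log n}{\varepsilon}\Big\}.$$

**Theorem 2 (local model).** Let $0<\varepsilon\le1$. Assume that $\min(n,\varepsilon^2m)$ exceeds a constant depending on $d$, and put $\ell=\log\min(n,\varepsilon^2m)$. Then
$$\mathrm{Err}^{\rm loc}_p\asymp_p\frac{\sqrt m\,\ell^d}{\varepsilon}\quad(1\le p<\infty),\qquad \mathrm{Err}^{\rm loc}_\infty\gtrsim\frac{\sqrt m\,\ell^{d+1/2}}{\varepsilon}.$$
If $n\le(\varepsilon^2m)^a$, the last bound is tight up to a factor depending on $a$ and $d$.

**Corollary 3.** Let $\varepsilon\le1$ and let $\varepsilon m$ be large. The optimal worst-case expected 1-Wasserstein error for releasing the empirical measure of $m$ points of $[0,1]$ under pure $\varepsilon$-DP is $\Theta\big(\log^{3/2}(\varepsilon m)/(\varepsilon m)\big)$.

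The table lists exponents of $\log n$ for $d\ge2$. It counts the earlier root-mean-square lower bound as a bound on maximum error too.

| Setting | Earlier lower bound | Tree or wavelet upper bound | Optimal exponent |
|---|---|---|---|
| Pure DP, maximum error | $d$ | $(3d+1)/2$ | $d+1$ |
| Pure DP, root-mean-square error | $d$ | $3d/2$ | $d+1/2$ |
| Small constant $\delta$, maximum error | $d$ | $d+1/2$ | $d+1/2$ |

To my knowledge, the following are new:

- the central lower bounds for $d\ge2$, apart from the known squared-error bound for constant $\delta$;
- the matching pure-DP upper bounds for $d\ge2$;
- the sharp local lower bounds for $d\ge2$, and for maximum error when $d=1$;
- the central lower bound for $p=1$ and $d=1$, which gives Corollary 3.

The Gaussian and local upper bounds are standard and are proved here for completeness. The upper bound in Corollary 3 is due to [BSV24].

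One regime remains open: the maximum error under approximate or local privacy when $n$ is superpolynomial in $\varepsilon m$ or $\varepsilon^2m$, respectively. Our lower bounds hold there, but we do not match them.

### 1.4 Method and credit

Our upper bounds resemble the scheme that Lalanne, Rodríguez-Vítores, Iutzeler and Loubes [LRIL26] use for optimal transport maps. They perturb the coefficients of the data in a localized wavelet basis, where each person affects boundedly many coefficients per scale. They then bound the error of a derived object through a norm of negative order, which discounts fine scales.

Here the derived object is the mixed antiderivative $F_X$ of the histogram, and the basis is the tensor Haar basis, as in [XWG11]. All $\log^dn$ scales contribute equally, so Laplace noise on the coefficients is wasteful. We use Gaussian noise instead and restore pure privacy with the sparse input smoothing that Zou [Zou26] introduced for multiplicative weights. Lemma 7 is a Gaussian instance of his smoothing principle, with a direct proof.

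The main contribution is the lower bound. It uses wavelet localization from the attacker's side: an added point shifts one wavelet coefficient of $F_X$ at each of about $\log^dn$ scales.

In the first coordinate we use the framework of [HL26], which builds on [BDL26, GKKMW23]. It consists of a four-ary tree, clipped probes, a telescoping bound and a random background dataset. The probes needed for maximum error are nonlinear, so that argument does not simply tensorize. We compose them with a linear functional of the other $d-1$ coordinates, in the spirit of Roth's orthogonal function method [Roth54]. This functional preserves the signal and divides the noise by $\log^{d-1}n$. Clipping converts the available $L^1$ control into the $L^2$ control that the functional needs, and a column-sum bound shows that little signal is lost.

## 2. The core lower bound

Let $L$ be a positive integer, and set $J=[4^L]$ and $Q=J^d$. For $z\in Q$ let $s_z(q)=\mathbf 1\{q\ge z\}$. We use the same notation in lower dimensions. For a histogram $x\in\mathbb R^Q$, let $Sx=\sum_zx_zs_z$. Let $\mathbf 1_z$ be the histogram of a single point at $z$.

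**Proposition 4.** There are $c_0,c_1\in(0,1]$, depending only on $d$, with the following property. Let $1\le k\le c_0L$. Let $Y_x$, for $x\in\{0,\dots,10\}^Q$, be random elements of $\mathbb R^Q$ such that
$$\Pr(Y_{x+\mathbf 1_z}\in E)\le e^k\Pr(Y_x\in E)+\tfrac14 \tag{P}$$
for all $x\in\{0,\dots,9\}^Q$, all $z\in Q$ and all Borel sets $E$. Then
$$\max_x\mathbb E\|Y_x-Sx\|_1\ge \frac{c_1L^d}{\sqrt k},\qquad \max_x\mathbb E\|Y_x-Sx\|_\infty\ge \frac{c_1L^{d+1/2}}{\sqrt k}.$$

### 2.1 One-dimensional facts

A *block* is a 4-adic subinterval of $J$ of length at least 4. The quarters of a block $I$, from left to right, are $I^0,I^1,I^2,I^3$.

For $t\in J$ and $1\le j\le L$, let $I_j(t)$ be the block of length $4^{L-j+1}$ containing $t$. Let $t_j$ be the index of its quarter containing $t$. For uniform $t$, the digits $t_j$ are independent and uniform, and $I_j(t)$ is determined by $t_1,\dots,t_{j-1}$. Put
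$$r_j(t)=\mathbf 1\{t_j=1\}-\mathbf 1\{t_j=3\},\qquad \nu(t)=\#\{j:t_j=1\}.$$
For $f:J\to\mathbb R$ define
$$D_If=\operatorname{avg}_{I^2}f-\operatorname{avg}_{I^0}f,\qquad D_I^*f=\max_{I^2}f-\max_{I^0}f .$$

**Lemma 5.** Let $t$ be uniform in $J$.

- **(a)** $\mathbb E\sum_j(D_{I_j(t)}f)^2\le8\|f\|_2^2$.
- **(b)** $\mathbb E\sum_j|D^*_{I_j(t)}f|\le8\|f\|_\infty$.
- **(c)** For fixed numbers $(b_I)$, put $Z=\sum_jr_j(t)b_{I_j(t)}$ and $V=\sum_jb_{I_j(t)}^2$. Then $\mathbb EZ^2=\frac12\mathbb EV$. Moreover $\Pr(Z\ge a,\ V\le v)\le e^{-a^2/(2v)}$ for all $a,v>0$.

*Proof.* (a) The functions $\psi_I=\mathbf 1_{I^2}-\mathbf 1_{I^0}$ are orthogonal, since each has mean zero and is constant on the quarters of its block. In the normalized inner product,
$$\frac{\langle f,\psi_I\rangle^2}{\|\psi_I\|_2^2}=\frac{|I|}{8|J|}(D_If)^2 .$$
The left side of (a) equals $\sum_I\frac{|I|}{|J|}(D_If)^2$, so Bessel's inequality applies.

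(b) For every block,
$$\max_If-\frac14\sum_{i=0}^3\max_{I^i}f=\frac14\sum_{i=0}^3\Big(\max_If-\max_{I^i}f\Big)\ge\frac14|D_I^*f| .$$
Multiply by $|I|/|J|$ and sum over blocks. The left side telescopes to $\max f-\operatorname{avg}f\le2\|f\|_\infty$.

(c) Given the earlier digits, $b_{I_j(t)}$ is fixed, and $r_j(t)\in[-1,1]$ has mean $0$ and variance $1/2$. This gives the identity. By Hoeffding's lemma it also gives $\mathbb E\exp(\theta Z-\theta^2V/2)\le1$. Apply Markov's inequality with $\theta=a/v$. ∎

### 2.2 The other coordinates

Write $Q=J\times U$ with $U=J^{d-1}$, and put $B=8^{d-1}$.

**Lemma 6.** There is a kernel $\tau:U\times U\to\mathbb R$ such that the functionals $T_uf=\sum_y\tau(u,y)f(y)$ have these properties.

- **(a)** $\operatorname{avg}_u(T_uf)^2\le B^2L^{2-2d}\|f\|_2^2$.
- **(b)** Every row sum and every column sum of $|\tau|$ is at most $B$.
- **(c)** $T_us_u=\rho(u)$, where $\rho(u)=\prod_{i=1}^{d-1}\big(4\nu(u^{(i)})/L\big)$ and the $u^{(i)}$ are the coordinates of $u$.

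*Proof.* For $d=1$, the set $U$ is a single point and we take $\tau=1$. For $d=2$ take
$$T_uf=\frac4L\sum_{j=1}^Lr_j(u)\,D_{I_j(u)}f .$$
By Lemma 5(a) and (c), $\operatorname{avg}_u(T_uf)^2\le\frac{16}{L^2}\cdot\frac12\cdot8\|f\|_2^2$. This is (a).

The $j$th summand has kernel entries of absolute value $16/(L|I|)$, where $|I|=4^{L-j+1}$. Each row and each column contains at most $|I|/2$ such nonzero entries. Summing over $j$ gives (b).

Finally, $D_{I_j(u)}s_u$ equals $1$ if $u_j=1$ and $0$ if $u_j=3$. This gives (c).

For general $d$, take the $(d-1)$-fold tensor power of this kernel. Operator norms on $L^2$, absolute row and column sums, and values on product functions all multiply. ∎

### 2.3 Proof of Proposition 4

We treat $p=\infty$ and $p=1$ together. Set $\beta=1/(5120B)$. Let $\alpha>0$ be a small constant, chosen below. Let $\operatorname{clip}$ denote truncation to the interval $[-H-1,H+1]$.

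For an array $w\in\mathbb R^{J\times U}$, a block $I$ and $y\in U$, define
$$
\begin{aligned}
p=\infty:&\quad A=\frac{\alpha L^{d+1/2}}{\sqrt k},&&H=\frac{8A}{\beta L},&&g_I(w,y)=\operatorname{clip}\big(D_I^*\,w(\cdot,y)\big);\\
p=1:&\quad A=\frac{\alpha L^{d}}{\sqrt k},&&H=\frac A\beta,&&g_I(w,y)=D_I\big(\operatorname{clip}w(\cdot,y)\big).
\end{aligned}
$$
Put $b_I(w,u)=T_u\,g_I(w,\cdot)$. For $z=(t,u)\in Q$, define the test
$$E_z=\Big\{w:\ \sum_jr_j(t)\,b_{I_j(t)}(w,u)\ge\frac L8,\quad\sum_jb_{I_j(t)}(w,u)^2\le\frac{L^2}{384k}\Big\}.$$
Throughout the proof, $z=(t,u)$ is uniform in $Q$.

**Step 1: a fixed array rarely passes.** Fix any $w$. Condition on $u$ and apply Lemma 5(c). This gives
$$\Pr_z(w\in E_z)\le e^{-3k}. \tag{1}$$

**Step 2: a small array plus $s_z$ usually passes.** We claim that
$$\|w\|_p\le A\quad\Longrightarrow\quad\Pr_z(w+s_z\in E_z)\ge\tfrac9{10}. \tag{2}$$
Fix such a $w$. Write $b_j=b_{I_j(t)}(w,u)$ and $b_j'=b_{I_j(t)}(w+s_z,u)$.

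*The noise.* For $p=\infty$ we have $|g_I|\le H+1$, so Lemma 6(a) gives
$$\mathbb E\sum_jb_j^2\le B^2L^{3-2d}(H+1)^2 .$$
For $p=1$, apply Lemma 6(a), and then Lemma 5(a) for each $y$. This gives
$$\mathbb E\sum_jb_j^2\le 8B^2L^{2-2d}(H+1)^2 .$$
Now substitute $H$, and use $(H+1)^2\le2H^2+2$ and $L\le c_0L^2/k$. In both cases,
$$\mathbb E\sum_jb_j^2\le\zeta\,\frac{L^2}{k},\qquad\text{where }\ \zeta=128B^2\Big(\frac{\alpha^2}{\beta^2}+c_0\Big). \tag{3}$$

*The signal.* Let $I=I_j(t)$ and $\gamma_j(y)=g_I(w+s_z,y)-g_I(w,y)$, so that $b_j'-b_j=T_u\gamma_j$. We record three facts.

(i) We always have $|\gamma_j|\le1$. Indeed, clipping is nondecreasing and 1-Lipschitz, and adding $s_z$ raises each of the two maxima or averages by an amount in $[0,1]$. By the row-sum bound, $|b_j'-b_j|\le B$.

(ii) If $t_j=3$, then $s_z$ vanishes on $(I^0\cup I^2)\times U$. Hence $\gamma_j=0$.

(iii) If $t_j=1$, then $s_z(q,y)$ equals $0$ for $q\in I^0$ and $s_u(y)$ for $q\in I^2$. So $0\le\gamma_j(y)\le s_u(y)$, and any shortfall comes from clipping. Precisely, $|\gamma_j(y)-s_u(y)|\le\omega_I(y)$, where
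$$\omega_I(y)=\begin{cases}\mathbf 1\{|D_I^*w(\cdot,y)|>H\},&p=\infty,\\[2pt] 4\operatorname{avg}_{q\in I}\mathbf 1\{|w(q,y)|>H\},&p=1.\end{cases}$$

The function $\omega_I$ does not depend on $u$, and
$$\mathbb E_t\sum_j\operatorname{avg}_y\omega_{I_j(t)}(y)\le4\beta L. \tag{4}$$
For $p=\infty$, Markov's inequality and Lemma 5(b) bound the left side by $8A/H=\beta L$. For $p=1$, the left side is $4L$ times the fraction of entries with $|w|>H$, and that fraction is at most $A/H=\beta$.

Define the remainder $R$ by
$$\sum_jr_j(t)b_j'=\rho(u)\nu(t)+\sum_jr_j(t)b_j+R. \tag{5}$$
By (ii), (iii) and Lemma 6(c),
$$|R|\le\sum_j\sum_y|\tau(u,y)|\,\omega_{I_j(t)}(y).$$
Average over $u$ using the column-sum bound, and then apply (4). This gives
$$\mathbb E|R|\le4B\beta L. \tag{6}$$

*The failure probabilities.* We bound four events.

- By (6), $\Pr(|R|>L/32)\le128B\beta=1/40$.
- By (3) and Lemma 5(c), applied for each fixed $u$, $\Pr\big(|\sum_jr_j(t)b_j|>L/32\big)\le512\zeta$.
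- By (3) and (i), $\mathbb E\sum_j(b_j')^2\le2\zeta L^2/k+2B^2L\le4\zeta L^2/k$. Hence $\Pr\big(\sum_j(b_j')^2>L^2/(384k)\big)\le1536\zeta$.
- The variables $\nu(t)$ and $\nu(u^{(i)})$ are $\mathrm{Binomial}(L,1/4)$. So $\rho(u)\nu(t)/L\to1/4$ in probability as $L\to\infty$. Since $L\ge1/c_0$, taking $c_0$ small ensures $\Pr(\rho(u)\nu(t)<3L/16)\le1/40$.

Choose $\alpha$ and $c_0$ so small that also $2048\zeta\le1/20$. With probability at least $9/10$, none of the four events occurs. In that case (5) is at least $3L/16-L/16=L/8$, and so $w+s_z\in E_z$. This proves (2).

**Step 3: the contradiction.** Suppose that $\mathbb E\|Y_x-Sx\|_p\le A/3$ for every $x$. For fixed $x$ and $z$, put
$$G(x,z)=\Pr(Y_x-Sx+s_z\in E_z).$$
By Markov's inequality and (2), $\mathbb E_zG(x,z)\ge\frac23\cdot\frac9{10}=\frac35$ for every $x$.

Now let $x$ be uniform in $\{0,\dots,9\}^Q$ and independent of $z$. For each fixed $z$, the laws of $x$ and $x+\mathbf 1_z$ are at total variation distance $1/10$. Therefore
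$$\mathbb E\,G(x+\mathbf 1_z,z)\ge\tfrac12 .$$
On the other hand, $S(x+\mathbf 1_z)=Sx+s_z$. So for fixed $x$ and $z$, condition (P) gives
$$G(x+\mathbf 1_z,z)=\Pr(Y_{x+\mathbf 1_z}-Sx\in E_z)\le e^k\Pr(Y_x-Sx\in E_z)+\tfrac14 .$$
The law of $Y_x-Sx$ does not depend on $z$. Averaging and using (1), we get $\frac12\le e^{-2k}+\frac14$. This is false for $k\ge1$. The proposition follows with $c_1=\alpha/3$. ∎

## 3. The lower bounds in Theorems 1 and 2

Since $\|w\|_p\ge\|w\|_1$, it suffices to treat $p=1$ and $p=\infty$.

### 3.1 Embedding the grid

Suppose that $4^L\le n-1$, and let $h=\lfloor(n-1)/4^L\rfloor$. Then $n/2\le h4^L\le n-1$. We use datasets supported on the points $hz$, for $z\in Q$, and on the padding point $*=(n-1,\dots,n-1)$.

Let $o$ be uniform in $[h]^d$ and independent of everything else. For $q\in Q$, the query $hq+o$ counts $hz$ exactly when $z\le q$, and it never counts $*$. For any array $w$ on $[n]^d$,
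$$\mathbb E_o\big\|\,q\mapsto w(hq+o)\big\|_p\le2^d\|w\|_p\qquad(p=1,\infty). \tag{7}$$

### 3.2 The central model

Let $L$ be the largest integer with $4^L\le n-1$ and $10L\,4^{Ld}\le\varepsilon m$. Then $L\asymp\ell$. Put
$$k=\min\{c_0L,\ \log(\varepsilon/(4\delta))\},\qquad K=\lfloor k/\varepsilon\rfloor .$$
The hypotheses give $k\ge1$, $k\asymp\lambda$ and $k/(2\varepsilon)\le K\le L/\varepsilon$.

For $x\in\{0,\dots,10\}^Q$, let $X^x$ have $Kx_z$ points at $hz$ for each $z$, and all remaining points at $*$. This is possible because $10K4^{Ld}\le m$. Given a private mechanism $M$, put $Y_x(q)=M(X^x)(hq+o)/K$.

The datasets $X^x$ and $X^{x+\mathbf 1_z}$ differ in $K$ points, provided we reserve $10K$ indices for each $z$ and fill the unused ones with $*$. Apply the privacy inequality $K$ times. The multiplicative factor is $e^{K\varepsilon}\le e^k$, and the additive term is
$$\delta\sum_{i<K}e^{i\varepsilon}\le\frac{\delta e^k}{\varepsilon}\le\frac14 .$$
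So (P) holds. Since $F_{X^x}(hq+o)=K\,Sx(q)$, Proposition 4 and (7) give
$$\mathrm{Err}_1\gtrsim\frac{KL^d}{\sqrt k}\asymp\frac{\ell^d\sqrt\lambda}{\varepsilon},\qquad \mathrm{Err}_\infty\gtrsim\frac{KL^{d+1/2}}{\sqrt k}\asymp\frac{\ell^{d+1/2}\sqrt\lambda}{\varepsilon}.$$

The second term in Theorem 1(c) comes from the standard packing argument. Let $K'=\min\{m,\lfloor\log n/(2\varepsilon)\rfloor\}$. For $0\le i\le n-2$, put the first $K'$ points at $(i,0,\dots,0)$ and the rest at $*$. These $n-1$ datasets have count arrays at pairwise $\|\cdot\|_\infty$ distance $K'$.

Suppose that the expected maximum error is less than $K'/4$. Then each of the disjoint open balls of radius $K'/2$ around these arrays has probability at least $1/2$ under its own dataset. By pure privacy, each has probability at least $e^{-\varepsilon K'}/2$ under the first dataset. Thus $n-1\le2\sqrt n$, which is false for $n\ge6$.

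### 3.3 The local model

Let $L$ be the largest integer with $4^L\le n-1$ and $10\cdot4^{Ld}\le\varepsilon\sqrt m$. Again $L\asymp\ell$. Put $\kappa=1/(6\varepsilon\sqrt m)$ and $K=m\kappa$.

Let $P_x$ give mass $\kappa x_z$ to $hz$ for each $z$, and the remaining mass to $*$. Draw $X\sim P_x^{\otimes m}$, run the protocol $M$, and put $Y_x(q)=M(X)(hq+o)/K$.

We verify (P) with $k=1$ by the standard likelihood factorization. Group the conditional densities of the messages by sender. The transcript $\pi$ then has density $\prod_if_i(\pi,X_i)$ with respect to a measure that does not depend on $X$. By privacy, for almost every transcript that can occur, the values $f_i(\pi,\cdot)$ are positive and within a factor $e^\varepsilon$ of each other.

Under $P^{\otimes m}$ the density is $\prod_if_i(\pi,P)$, where $f_i(\pi,P)=\int f_i(\pi,\cdot)\,dP$. Take $P=P_x$ and $P'=P_{x+\mathbf 1_z}$, and put $a_i=f_i(\pi,P')/f_i(\pi,P)$. Since $P'$ is obtained from $P$ by moving mass $\kappa$,
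$$|a_i-1|\le\kappa(e^\varepsilon-1)\le\frac1{3\sqrt m}.$$
Also $\mathbb E_Pa_i=1$, because $a_i$ is the likelihood ratio for the experiment in which only user $i$ is drawn from $P'$.

We have $-\log a\le-(a-1)+(a-1)^2$ for $|a-1|\le\frac12$. So the Kullback–Leibler divergence between the two transcript laws is
$$\sum_i\mathbb E_P[-\log a_i]\le\tfrac19 .$$
By Pinsker's inequality their total variation distance is less than $1/4$. This proves (P).

The count $F_X(hq+o)$ is binomial with mean $K\,Sx(q)$, and it does not depend on $o$. By Hoeffding's inequality and a union bound over $Q$, its expected maximum deviation from that mean is $O(\sqrt{mL})$. Proposition 4 and (7) now give
$$2^d\,\mathrm{Err}_1^{\rm loc}\ge c_1KL^d-O(\sqrt{mL}),\qquad 2^d\,\mathrm{Err}_\infty^{\rm loc}\ge c_1KL^{d+1/2}-O(\sqrt{mL}).$$
Since $K=\sqrt m/(6\varepsilon)$, the subtracted terms are negligible for large $L$. This proves the lower bounds in Theorem 2.

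## 4. The upper bounds

### 4.1 The wavelet representation

In Sections 4.1–4.3 we bound the error of each query separately. We may therefore enlarge $n\ge2$ to a power of two. Let $N=n^d$.

The one-dimensional Haar system consists of the constant function $1$ and, for each dyadic interval of length at least 2, the function equal to $1$ on its left half and $-1$ on its right half. Let $\chi$ range over the $d$-fold tensor products of these functions. They form an orthogonal basis of $\mathbb R^{[n]^d}$.

For a histogram $x$, let $Wx=\big(\sum_zx_z\chi(z)\big)_\chi$ be its coefficient vector, and let $v_z=W\mathbf 1_z$. Expanding $x$ in the basis gives
$$\sum_{z\le q}x_z=\langle a(q),Wx\rangle,\qquad a_\chi(q)=\frac1{|\operatorname{supp}\chi|}\sum_{z\le q}\chi(z),$$
where the inner product is now the Euclidean one.

Each point lies in the support of exactly $\Delta^2$ basis functions, where $\Delta=(1+\log_2n)^{d/2}$. Moreover $|a_\chi(q)|\le1$, and $a_\chi(q)=0$ unless $q\in\operatorname{supp}\chi$. So the Euclidean norms satisfy
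$$|v_z|=\Delta,\qquad|a(q)|\le\Delta. \tag{8}$$
Each mechanism below privately estimates $Wx$, and answers $q$ by taking the inner product with $a(q)$.

### 4.2 Pure privacy

**Lemma 7** (cf. [Zou26]). Let $\theta>0$, $0<\eta\le1$ and $s\ge\frac2\theta\sqrt{\log(8/\eta)}$. Let $g$ be standard normal. Independently, let $\xi$ be $0$ with probability $1-\eta$, and Laplace with scale $4/\theta$ otherwise. Then the density $f$ of $sg+\xi$ satisfies $|f'|\le\theta f$.

*Proof.* By rescaling we may assume $s=1$. Then $\theta\ge2$ and $e^{-\theta^2/4}\le\eta/8$.

Write $f=(1-\eta)\varphi+\eta\psi$, where $\varphi$ is the standard normal density and $\psi$ is its convolution with $\frac\theta8e^{-\theta|\cdot|/4}$. We have $|\psi'|\le\theta\psi/4$ and $|\varphi'(y)|=|y|\varphi(y)$. This proves the claim for $|y|\le\theta$.

By symmetry it remains to treat $y>\theta$. There,
$$\psi(y)\ge\Pr(0\le g\le1)\,\frac\theta8e^{-\theta y/4}\ge\frac\theta{24}e^{-y^2/4}.$$
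The function $ye^{-y^2/4}$ decreases on $[2,\infty)$. Hence
$$y\varphi(y)\le\frac{\theta e^{-\theta^2/4}}{\sqrt{2\pi}}\,e^{-y^2/4}\le\frac{\theta\eta}{20}e^{-y^2/4}\le\frac34\theta\eta\,\psi(y),$$
where the last step uses $\theta\ge2$. Therefore $|f'(y)|\le\theta\eta\,\psi(y)\le\theta f(y)$. ∎

**The mechanism.** Independently for each $z\in[n]^d$, let $\xi_z$ be $0$ with probability $1-1/N$, and Laplace with scale $8/\varepsilon$ otherwise. Let $G$ be an independent standard Gaussian vector in $\mathbb R^N$. Release
$$W(x+\xi)+\sigma G,\qquad\sigma=\frac{4\Delta}{\varepsilon}\sqrt{\log(8N)} .$$

**Privacy.** Let $Z=W\xi+\sigma G$, and fix $z$. Separate the component of $G$ along $v_z$ to write
$$Z=\Big(\frac\sigma\Delta\,g+\xi_z\Big)v_z+Z',$$
where $g$ is standard normal and $g,\xi_z,Z'$ are independent. Apply Lemma 7 with $\theta=\varepsilon/2$ and $\eta=1/N$, conditionally on $Z'$. This gives
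$$\Pr(Z\pm v_z\in E)\le e^{\varepsilon/2}\Pr(Z\in E)$$
for every Borel set $E$. Replacing one data point shifts $Wx$ by $v_z-v_{z'}$ for some $z,z'$. Two applications of the inequality show that the mechanism is $(\varepsilon,0)$-DP.

**Accuracy.** The error at $q$ is
$$w(q)=\sigma\langle a(q),G\rangle+\sum_{z\le q}\xi_z .$$
By (8), the first term is Gaussian with standard deviation at most $\sigma\Delta$. For the second term,
$$\mathbb E\exp\Big(\frac\varepsilon{16}\sum_z|\xi_z|\Big)=(1+1/N)^N\le e .$$
So for all $q$ and all $p\ge1$,
$$\big(\mathbb E|w(q)|^p\big)^{1/p}\lesssim\sqrt p\,\Lambda+p/\varepsilon, \tag{9}$$
with $\Lambda=\varepsilon^{-1}\log^{d+1/2}n$.

### 4.3 Approximate and local privacy

**Approximate privacy.** Release $Wx+\sigma G$, with $\sigma=2\Delta\sqrt{8\log(\varepsilon/\delta)}/\varepsilon$. For neighbouring datasets the log-likelihood ratio is distributed as $\mu g+\mu^2/2$, where $g$ is standard normal and $\mu\le\varepsilon/\sqrt{8\log(\varepsilon/\delta)}$. The additive privacy term is at most
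$$\mathbb E\big(1-e^{\varepsilon-\mu g-\mu^2/2}\big)_+\le\mathbb E(\mu g-\varepsilon/2)_+\le\mu\,\varphi\Big(\frac{\varepsilon}{2\mu}\Big)\le\delta .$$
Thus the mechanism is $(\varepsilon,\delta)$-DP, and (9) holds with $\Lambda=\varepsilon^{-1}\log^dn\,\sqrt{\log(\varepsilon/\delta)}$.

**Local privacy** (cf. [DJW18, ENU20]). A user holding $z$ draws a standard Gaussian vector $G$ and sends $(G,b)$. Here $b=\operatorname{sign}\langle G,v_z\rangle$ with probability $e^\varepsilon/(1+e^\varepsilon)$, and $b$ has the opposite sign otherwise. This is an $\varepsilon$-local protocol.

The vector $\hat v=\Delta\sqrt{\pi/2}\,\coth(\varepsilon/2)\,bG$ has mean $v_z$. By (8), $\langle a(q),\hat v\rangle$ has subgaussian norm $O(\Delta^2/\varepsilon)$. Summing the $m$ independent estimates gives (9) with $\Lambda=\varepsilon^{-1}\sqrt m\,\log^dn$.

**Consequences of (9).** For all three mechanisms,
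$$\big(\mathbb E\|w\|_p^p\big)^{1/p}\lesssim_p\Lambda,\qquad\mathbb E\|w\|_\infty\lesssim\Lambda\sqrt{\log n}. \tag{10}$$
For the second bound, take $p=1+\log N$ and use $\|w\|_\infty\le N^{1/p}\|w\|_p$.

In the central model we use the better of the pure and the approximate mechanism. This proves the upper bounds on maximum error in Theorem 1(b) and Theorem 2.

### 4.4 Finite $p$ on large grids

Let $m_*=\varepsilon m$ in the central model and $m_*=\varepsilon^2m$ in the local model. Put $n'=\lceil m_*^p\rceil$. If $n\le n'$, then $\log n\lesssim_p\ell$, and (10) gives the required bound.

Otherwise, split each axis into $n'$ intervals of length at most $2n/n'$. Run the mechanism on the coarse grid, and answer $q$ with the estimate for its cell. Since $\log n'\lesssim_p\ell$, the bound (10) controls the noise.

The rounding error at $q$ is at most $\sum_{i=1}^dC_i(q_i)$. Here $C_i(q_i)$ counts the data points whose $i$th coordinate lies in the same interval as $q_i$. We have $\|C_i\|_p^p\le2m^p/n'$, and so $\|C_i\|_p\le2m/m_*$. This is $2/\varepsilon$ in the central model and at most $2\sqrt m/\varepsilon$ in the local model.

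This completes the proofs of Theorem 1(a) and Theorem 2. The argument bounds $(\mathbb E\|w\|_p^p)^{1/p}$, so it also gives the root-mean-square rate in the table.

### 4.5 Maximum error under pure privacy on large grids

It remains to prove the upper bound in Theorem 1(c). For $n\le\varepsilon m$ it follows from (10). Error $m$ is always achievable by outputting zero. So it suffices to achieve error $O((\ell^{d+1}+\log n)/\varepsilon)$ when $n>\varepsilon m$.

We use the private partition of [DNRR15]. It relies on the following fact [DR14, Theorem 3.23]. Add $\mathrm{Lap}(2/\varepsilon')$ noise to a threshold, and independent $\mathrm{Lap}(4/\varepsilon')$ noise to each of a sequence of counts. Report the first noisy count that reaches the noisy threshold, giving only its index. This procedure is $\varepsilon'$-DP under insertion or deletion of a point.

Set $\varepsilon'=\varepsilon/(4d)$ and $\Gamma=(4/\varepsilon')\log(2dn^2)$. Scan each axis from left to right. From a starting position $a$, run the procedure with threshold $3\Gamma$ on the numbers of points whose coordinate lies in $[a,b]$, for $b=a,a+1,\dots$. When it stops at $b$, output the interval $[a,b]$ and restart at $b+1$ with fresh noise. Close the last interval at $n-1$.

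The probability of a given partition is a product with one factor per interval. Inserting or deleting a point changes only one factor, by a ratio of at most $e^{\varepsilon'}$. So the $d$ partitions together are $(\varepsilon/2)$-DP under replacement.

With probability at least $1-1/n$, all of the at most $2dn$ noise variables have absolute value at most $\Gamma$. On this event:

- Each interval except the last contains at least $\Gamma$ points. So each axis has at most $m/\Gamma+1\le\varepsilon m$ intervals.
- Each interval, with its right endpoint removed, contains at most $5\Gamma$ points.

Run the mechanism of Section 4.2 on the product partition, with privacy parameter $\varepsilon/2$. To answer $q$, round each coordinate down to the nearest right endpoint of an interval. If some coordinate has no such endpoint, answer $0$. Truncate all answers to $[0,m]$. By composition, the whole mechanism is $(\varepsilon,0)$-DP.

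On the good event, rounding costs at most $5d\Gamma=O(\log n/\varepsilon)$, and by (10) the expected maximum noise is $O(\ell^{d+1}/\varepsilon)$. The bad event contributes at most $m/n\le1/\varepsilon$. This completes the proof of Theorem 1. ∎

## 5. Proof of Corollary 3

On $[0,1]$, the distance $W_1$ is the $L^1$ distance between distribution functions. Let $n=\lceil\varepsilon m\rceil$.

For the lower bound, take $X\in[n]^m$ and run the given mechanism on the points $X_i/n$. Let $\Phi$ be the distribution function of its output, and put
$$M(X)(q)=mn\int_{q/n}^{(q+1)/n}\Phi .$$
The true distribution function equals $F_X(q)/m$ on $[q/n,(q+1)/n)$. So $\|M(X)-F_X\|_1$ is at most $m$ times the $W_1$ error. Apply Theorem 1(a) with $d=p=1$ and $\delta=0$.

For the upper bound, round the points to the grid $\{q/n:q\in[n]\}$, at cost at most $1/n$. Run the mechanism of Section 4.2 and divide its output by $m$. Return the probability measure on the grid whose distribution function is closest to the result in $\|\cdot\|_1$. This last step at most doubles the error. ∎
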